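# The group of $C^2$ circle diffeomorphisms is simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mather proved in 1974–75 that the identity component of the group of compactly supported $C^r$ diffeomorphisms of a connected $n$-manifold is simple when $r\ne n+1$, and he left the case $r=n+1$ open. This paper settles that case in dimension one.

(1) The groups $\mathrm{Diff}^2_c(\mathbb R)$ and $\mathrm{Diff}^2_+(S^1)$ are perfect, and hence simple.

(2) Consequently, Haefliger's classifying space for transversely oriented $C^2$ foliations of codimension one is 2-connected.

As in Shen's work on the Weil–Petersson class, a factorization problem is written as an equation between pull-backs of logarithmic derivatives. We solve this equation scale by scale, using random perturbations.

## 1 Introduction and statement of main results

Let $X$ be a connected smooth manifold and $1\le r\le\infty$. We write $\mathrm{Diff}^r_c(X)$ for the group of $C^r$ diffeomorphisms joined to the identity by a compactly supported isotopy. For the circle, this is the group $\mathrm{Diff}^r_+(S^1)$ of all sense-preserving $C^r$ diffeomorphisms. Products of maps denote compositions, and $[f,h]=fhf^{-1}h^{-1}$. A group is *perfect* if it is generated by commutators.

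Epstein [Ep] proved that the commutator subgroup of $\mathrm{Diff}^r_c(X)$ is simple, so simplicity of this group is equivalent to perfectness. For $r=\infty$, perfectness is due to Herman [He] for tori and to Thurston [Th] in general. Mather [Ma3] proved it for every finite $r\neq\dim X+1$.

The remaining case is known as Mather's problem; see [Ba] and [KK] for background. Mather showed that the linearized equation behind his proof breaks down at $r=\dim X+1$ [Ma4]. He also showed that a close relative of $\mathrm{Diff}^2_c(\mathbb R)$, the group of $C^1$ diffeomorphisms with derivative of bounded variation, is not perfect [Ma5]. Chang–Kim–Koberda [CKK] extended his positive results on one-manifolds to further moduli of continuity. As far as we know, the case $r=\dim X+1$ has not been decided for any manifold.

**Theorem 1.1.** *The groups $\mathrm{Diff}^2_c(\mathbb R)$ and $\mathrm{Diff}^2_+(S^1)$ are perfect, and therefore simple.*

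Let $B\overline\Gamma{}^2_1$ be the classifying space for transversely oriented $C^2$ Haefliger structures of codimension one. It is simply connected [Ha], and its loop space has the integral homology of the discrete group $\mathrm{Diff}^2_c(\mathbb R)$ [Ma2]. Thus $\pi_2(B\overline\Gamma{}^2_1)$ is the abelianization of that group, and we obtain

**Corollary 1.2.** *The space $B\overline\Gamma{}^2_1$ is 2-connected.*

Our starting point comes from Shen [Sh]. For an increasing $C^2$ diffeomorphism $h$, put $N_h=(\log h')'$, $h^*\alpha=(\alpha\circ h)h'$ and $h_*=(h^{-1})^*$. Then
$$N_{fh}=h^*N_f+N_h.\tag{1.1}$$
Shen used the integrated form of (1.1) to turn the welding relation $f\circ h=g$ into a linear equation involving a pull-back operator. He solved it for small data and reached the general case through the group law.

We apply this plan to commutators. Splitting $N_h$ into pieces $\beta_j$ factors $h$. Conjugating the factors replaces $\sum\beta_j$ by $\sum g_{j*}\beta_j$, and we want the new sum to be smaller. For fixed maps $g_j$ this is an expansion problem, of the kind solved by Bourgain–Yehudayoff [BY]. Their theorem motivated our approach, but it does not apply: the $g_j$ must satisfy a second order equation containing the $\beta_j$. We therefore construct both together. A bounded correction of $g_j''$ that oscillates at scale $w$ moves $g_j$ by only $O(w^2)$. This leaves room for random perturbations of very small $C^2$ norm to keep the $g_j$ in general position.

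Two further devices are borrowed. The peeling in Section 3 is the usual one from the theory of cores of random graphs (see [PSW]). The summation in Section 7 is a form of Mather's infinite repetition argument [Ma1] (compare [BIP]). The only substantial results we use are Epstein's theorem, Azuma's inequality [Az], and Mather's theorem that $\mathrm{Diff}^3_c(\mathbb R)$ is perfect.

Section 2 sets up the equation and states three reduction steps. Sections 3 and 4 contain the construction, and Sections 5 and 6 apply it to the two main steps. Theorem 1.1 is proved in Section 7, and Section 8 lists open problems.

## 2 Preliminary results on logarithmic derivatives

We write $\|\cdot\|$ for the supremum norm. Fix an even smooth probability density $K$ supported in $[-1,1]$, and set $K_\rho(x)=K(x/\rho)/\rho$. There is a function $\Theta_\rho$, supported in $[-\rho,\rho]$, with
$$\delta_0-K_\rho=\Theta_\rho'',\qquad \|\Theta_\rho\|_{L^1}\le C\rho^2,\qquad\|\Theta_\rho'\|_{L^1}\le C\rho.\tag{2.1}$$
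In particular, $f-K_\rho*f$ has a primitive bounded by $C\rho\|f\|$.

For $\alpha\in C_c(\mathbb R)$, let $h_\alpha$ be the diffeomorphism with $N_{h_\alpha}=\alpha$ that is the identity near $-\infty$. It is affine near $+\infty$, and these maps form a group.

In Sections 2–6 we fix $0<r\le1$ and a sufficiently small $\varepsilon>0$, and we put $\Lambda=\log^2(1/\varepsilon)$. The positive constants $C,c$ in a conclusion, and the required smallness of $\varepsilon$, may depend on the constants and fixed parameters in the hypothesis. They never depend on $r$ or on the particular functions involved, and $C,c$ never depend on $\varepsilon$.

A continuous function $\alpha$ is *admissible* if $\|\alpha\|\le C\varepsilon$ and its support lies in $[-r-C\varepsilon^{1/3},r+C\varepsilon^{1/3}]$. We then call $h_\alpha$ admissible too. Admissible maps have derivative $1+O(\varepsilon)$. By (1.1), their inverses and their products of bounded length are admissible.

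A word is *balanced* if each letter has total exponent zero. Two admissible functions are *equivalent*, written $\alpha\sim\tilde\alpha$, if $h_\alpha h_{\tilde\alpha}^{-1}$ is a balanced word of length at most $C\Lambda$ in letters $h_\beta$ with $\operatorname{supp}\beta\subset[-3,3]$ and $\|\beta\|\le C\varepsilon^{1/3}$. We use transitivity only a bounded number of times.

Let $t>0$ and $0\le\gamma\le1$. An admissible $\alpha$ has *type* $(t,\gamma)$ if $\{|\alpha|>t\varepsilon\}$ is covered by finitely many intervals $I$ with
$$\sum|I|^{1-\gamma}\le e^{-c\Lambda}.\tag{2.2}$$
For $\gamma=1$ this family must be empty, so $\|\alpha\|\le t\varepsilon$.

**Lemma 2.1.** *Let $\alpha=\alpha_1+\dots+\alpha_Q$, with $Q$ fixed and admissible summands, and put $U_q=h_{\alpha_1+\dots+\alpha_{q-1}}$. Suppose each $U_{q*}\alpha_q$ is equivalent to a function of type $(t_q,\gamma)$. Then $\alpha$ is equivalent to a function of type $(t,\gamma)$, for any fixed $t>\sum t_q$.*

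*Proof.* We have $h_\alpha=f_Q\cdots f_1$, where $f_q=U_{q+1}U_q^{-1}$ and $N_{f_q}=U_{q*}\alpha_q$. Replacing each factor by its equivalent changes the product by a balanced word. By (1.1), $N$ of the new product is a sum of admissible pull-backs of functions of types $(t_q,\gamma)$. $\square$

Fix $k\ge3$. For $g=(g_1,\dots,g_k)$ and $\beta=(\beta_1,\dots,\beta_k)$, define
$$S_j(g,\beta)=g_j'\sum_{i<j}\big(\beta_i-(g_i^{-1}g_j)^*\beta_i\big).\tag{2.3}$$
This is linear in $\beta$. The equation that we shall solve approximately is $g_j''=S_j(g,\beta)$.

**Lemma 2.2.** *Let $\alpha$, $\beta_j$ and $g_j$ be admissible, and put $\nu_j=(g_j''-S_j(g,\beta))/g_j'$. Then*
$$\alpha\sim\sum_j g_{j*}\beta_j+e,$$
*where $e$ is a sum of $2k+1$ terms, each an admissible pull-back of $\alpha-\sum\beta_j$ or of some $\pm\nu_j$.*

*Proof.* Let $U_0=V_0=\mathrm{id}$ and
$$U_j=h_{\sum_{i\le j}\beta_i},\quad V_j=h_{\sum_{i\le j}g_{i*}\beta_i},\quad c_j=V_{j-1}g_jU_{j-1}^{-1},\quad\hat c_j=V_jg_jU_j^{-1}.$$
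Applying (1.1) to $c_jU_{j-1}=V_{j-1}g_j$ gives
$$U_{j-1}^*N_{c_j}=N_{g_j}+g_j^*N_{V_{j-1}}-N_{U_{j-1}}=\nu_j.$$
Since $g_j^*g_{j*}\beta_j=\beta_j$, we also have $U_j^*N_{\hat c_j}=\nu_j$.

Write $h_\alpha=fU_k$, so that $N_f=U_{k*}(\alpha-\sum\beta_j)$, and set
$$h=f\,c_1\hat c_1^{-1}\cdots c_k\hat c_k^{-1}\,V_k.$$
Then $h_\alpha h^{-1}$ is balanced in the letters $f,U_j,V_j,g_j$ $(1\le j\le k)$. By (1.1), $N_h$ has the stated form. $\square$

Here are the three reduction steps.

**Proposition 2.3.** *Let $\alpha$ be continuous and supported in $[-r,r]$, with $\|\alpha\|\le\varepsilon$. Then $h_\alpha=s\,h_{\alpha_1}$, where $s$ is admissible, $\|N_s\|_{C^1}\le C\varepsilon^{1/3}$, and $\alpha_1$ is equivalent to a function of type $(1/4,0)$.*

**Proposition 2.4.** *Let $t'>t$. Every function of type $(t,0)$ is equivalent to one of type $(t',10^{-6})$.*

**Proposition 2.5.** *Let $t'>t$ and $0<\gamma<1$. Every function of type $(t,\gamma)$ is equivalent to one of type $(t',\min(1.3\gamma,1))$.*

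*Proof of Proposition 2.3.* Put $\rho=\varepsilon^{2/3}$ and $\alpha_1=\alpha-K_\rho*\alpha$. Then $N_s=(h_{\alpha_1})_*(K_\rho*\alpha)$ satisfies the stated bound.

Let $m=\lceil\Lambda\rceil$, $U_j=h_{j\alpha_1/m}$ and $f_j=U_jU_{j-1}^{-1}$. By (1.1) and (2.1),
$$\|N_{f_j}\|\le C\varepsilon/m,\qquad\|\log f_j'\|\le C\varepsilon\rho/m.$$
Choose independent $t_j$, uniform in $[-\varepsilon^{1/3},\varepsilon^{1/3}]$. Put $\tau_j=\mathrm{id}+t_j\chi$, where $\chi$ is smooth, vanishes on $(-\infty,-3]$ and equals $1$ on $[-2,\infty)$. Define $V_0=\mathrm{id}$ and $V_j=\tau_jf_j\tau_j^{-1}V_{j-1}$. Then $\alpha_1\sim N_{V_m}$, and
$$N_{V_m}(x)=\sum_{j=1}^mV_{j-1}'(x)\,N_{f_j}(V_{j-1}(x)-t_j).$$
The $j$-th term is $O(\varepsilon/m)$. Its mean, given $t_1,\dots,t_{j-1}$, is $O(\varepsilon^{4/3}/m)$. Azuma's inequality gives $\mathbb P(|N_{V_m}(x)|\ge\varepsilon/4)\le2e^{-cm}$. Hence, for some choice of the $t_j$, the compact set $\{|N_{V_m}|\ge\varepsilon/4\}$ has measure at most $e^{-c\Lambda}$. $\square$

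## 3 Some lemmas on trees

Consider the $k$-regular tree with root $o$, with edges labelled $1,\dots,k$ so that the labels at each vertex are distinct. Vertices at even distance from $o$ are *sources*, and the others are *targets*. For a source $v$, let $|v|$ be half its distance from $o$.

A *system* is a $k$-tuple $g$ of $C^2$ diffeomorphisms of $\mathbb R$ with derivatives in $[1/2,2]$. Given $x$, we assign a *position* $X_v=X_v(g,x)$ to each vertex: $X_o=x$, and $X_y=g_j(X_v)$ whenever an edge labelled $j$ joins a source $v$ to a target $y$. By induction,
$$|X_v(g,x)-X_v(\tilde g,\tilde x)|\le4^{|v|+1}\big(|x-\tilde x|+\|g-\tilde g\|\big).\tag{3.1}$$
The same estimate holds when each edge carries its own map.

A *$g$-path of length $L$* is a geodesic with $2L$ edges between two sources, together with the positions of its vertices. We often identify its $L+1$ sources with their positions.

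A *$0$-tree* at a source $v$ is $\{v\}$. A *$(D+1)$-tree* at $v$ consists of $v$ and of $D$-trees at two grandchildren of $v$ that have different parents.

Let $\Omega$ be a set of sources, and put $\Omega_0=\Omega$. An edge at $v\in\Omega_d$ is *free at step $d$* if its target has no other neighbour in $\Omega_d$. Let $\Omega_{d+1}$ consist of those $v\in\Omega_d$ with at least three edges that are not free at step $d$. If $v\in\Omega_d\setminus\Omega_{d+1}$ and $d<D$, distribute a unit weight equally among its free edges. All other edges get weight zero. Let $\Psi_j^D(\Omega)$ be the weight of the edge labelled $j$ at $o$.

**Lemma 3.1.**

1. *The total weight at any target is at most $1/(k-2)$.*
2. *The sum $\sum_j\Psi^D_j(\Omega)$ is $1$ if $o\in\Omega\setminus\Omega_D$, and $0$ otherwise.*
3. *If $o\in\Omega_D$, then $\Omega$ contains a $D$-tree at $o$.*
4. *$\Psi^D(\Omega)$ depends only on the set of $v$ with $|v|\le D$ for which all sources from $o$ to $v$ lie in $\Omega$.*

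*Proof.* A source removed at step $d$ has at least $k-2$ free edges. Suppose two neighbours of a target are removed at steps $d\le d'$. Both lie in $\Omega_d$, so the edge of the first to this target is not free. This proves (1). For (3), at each source use two non-free edges other than the edge of arrival. Assertions (2) and (4) follow from the definition. $\square$

We now smooth these weights. Fix an admissible $\alpha$. Given a Borel set $F$ and $\ell>0$, take independent variables $t_v$ with density $K$, and put $\Omega=\{v:X_v(g,x)+\ell t_v\in F\}$. Define
$$\beta_j[g,\ell,D,F](x)=\mathbb E_t\big(\alpha(x+\ell t_o)\Psi_j^D(\Omega)\big),\tag{3.2}$$
$$p[g,\ell,D,F](x)=\mathbb P_t(\Omega\text{ contains a }D\text{-tree at }o).\tag{3.3}$$

**Lemma 3.2.**

1. *$|\beta_j|\le\|\alpha\|$ and $|\sum_jg_{j*}\beta_j|\le2\|\alpha\|/(k-2)$.*
2. *$|K_\ell*(\alpha1_F)-\sum_j\beta_j|\le\|\alpha\|p$. Increasing $D$ changes $\beta_j$ by at most $\|\alpha\|p$.*
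3. *Changing $x$ or $g$ by at most $\delta$ changes $\beta_j$ and $p$ by at most $C^{D+1}\delta/\ell$.*
4. *Replacing $F$ by $F'$ changes $\beta_j$ by at most $C^{D+1}|F\triangle F'|$ in $L^1$.*

*Proof.* The trees rooted at the points $g_j^{-1}(y)$ are the same tree, seen from the $k$ neighbours of a target at $y$. So (1) follows from Lemma 3.1(1). Part (2) follows from Lemma 3.1(2),(3).

As functions of the positions, (3.2) and (3.3) are convolutions with $K_\ell$ in each of at most $C^{D+1}$ variables. Together with (3.1), this gives (3). For (4), sum over $v$ the probability that $X_v+\ell t_v\in F\triangle F'$, and integrate using $\partial_xX_v\ge4^{-D}$. $\square$

## 4 A random solution of the pull-back equation

Let $\alpha$ be admissible and vanish outside a finite union of intervals $E$. We assume that the $\varepsilon$-neighbourhood of $E$ lies in $J=[-r-C\varepsilon^{1/3},r+C\varepsilon^{1/3}]$.

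Let $b=1.001$, and fix an integer $R$ with $5\le b^R\le6$. For a constant $c_0>0$ to be chosen, set
$$a_n=\exp(-c_0\Lambda b^n),\qquad\varepsilon_n=2^{-n}\varepsilon^2,$$
$$d_n=a_n^{0.49},\quad s_n=a_n^{0.51},\quad w_n=a_n^{0.65},\quad\omega_n=a_n^{0.66},\quad\ell_n=a_n^{1.0005}.\tag{4.1}$$
An *$n$-cell* is an interval $[ia_n,(i+1)a_n]$ with $i\in\mathbb Z$.

Below, $o(1)$ tends to zero with $\varepsilon$, uniformly in $n$, and all constants are independent of $n$. Both $1/\varepsilon_n$ and $\exp(Cb^n)$ are $a_n^{-o(1)}$. In particular, the number of sources with $|v|\le Cb^n$ and the corresponding factor in (3.1) are $a_n^{-o(1)}$.

Fix a smooth $\psi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The *noise of stage $n\ge0$* is
$$\phi^n_j(y)=\sum_{z\in J\cap d_n\mathbb Z}\psi\Big(\frac{y-z}{d_n}\Big)\big(\xi^n_{j,z}+\eta^n_{j,z}(y-z)\big).\tag{4.2}$$
All coefficients are independent, with $\xi^n_{j,z}$ uniform in $[-a_n,a_n]$ and $\eta^n_{j,z}$ uniform in $[-s_n,s_n]$. Thus
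$$\|\phi^n\|\le Ca_n,\qquad\|(\phi^n)'\|\le Cs_n,\qquad\|(\phi^n)''\|\le Ca_n^{0.02}\le\varepsilon_n.$$
Let $\mathcal F_n$ be the $\sigma$-field generated by the stages up to $n$.

Consider an edge labelled $j$ whose source $y_0$ is within $\varepsilon/2$ of $E$. The term of (4.2) with $z$ nearest to $y_0$ is affine on $|y-y_0|\le d_n/2$. We call its coefficients the stage $n$ *offset* and *slope* of the edge.

Sections 5 and 6 will specify integers $D_n\le Cb^n$ and $\mathcal F_n$-measurable sets $F_n\subset E$. Start from $g_j^{-1}=\mathrm{id}$ (the superscript is the stage) and $u^{-1}=\beta^{-1}=0$. At stage $n\ge0$, define
$$g^n=g^{n-1}+u^{n-1}+\phi^n,\qquad\beta^n=\beta[g^n,\ell_n,D_n,F_n],\qquad p^n=p[g^n,\ell_n,D_n,F_n],$$
$$\Delta^n=S(g^n,\beta^n-\beta^{n-1}),\qquad B_n=\{\max_j|K_{w_n}*\Delta^n_j|>\varepsilon_n\}.$$
Let $B_n^+$ be the $(w_n/\varepsilon_n)$-neighbourhood of $B_n$. By mollifying an indicator, choose $0\le\zeta_n\le1$ equal to $1$ on $B_n$ and supported in $B_n^+$, with $i$-th derivative $O((\varepsilon_n/w_n)^i)$ for $i=1,2$. Put
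$$\chi_n=\prod_{i\le n}(1-\zeta_i),\qquad u^n=\chi_n\cdot(\Theta_{w_n}*\Delta^n).\tag{4.3}$$
All objects of stage $n$ are $\mathcal F_n$-measurable. The size of $B_n$ will be controlled by
$$\theta_n=\sum_j\int\big(|K_{\omega_n}*(\beta_j^n-\beta_j^{n-1})|-\varepsilon_n^2\big)_+\,dx.\tag{4.4}$$

**Lemma 4.1.** *The maps $g_j^n$ and $g_j^n+u_j^n$ are admissible, and*
$$\|u^n\|\le Cw_n^2,\qquad\|(u^n)'\|\le Cw_n,\qquad\|g^n-g^{n-1}\|\le Ca_n.\tag{4.5}$$
*Outside $B_0^+\cup\dots\cup B_n^+$ we have $(g^n+u^n)''=S(g^n,\beta^n)+O(\varepsilon^2)$. The set $B_n^+$ is covered by at most $C\theta_n/(\varepsilon_nw_n)$ intervals of length $Cw_n/\varepsilon_n$.*

*Proof.* Suppose inductively that $g^0,\dots,g^n$ are systems with second derivatives bounded by $1$. Then $S^n=S(g^n,\beta^n)$ and $\Delta^n$ are $O(\varepsilon)$. The numbers $\varepsilon_i/w_i$ increase at least geometrically, so $\chi_n$ satisfies the same derivative bounds as $\zeta_n$. Now (2.1) gives (4.5), and also $(u^n)''=\chi_n\Delta^n+O(\varepsilon_n)$.

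By Lemma 3.2(3), $\beta^{n-1}$ has Lipschitz constant at most $\ell_{n-1}^{-1-o(1)}$. Therefore
$$|S(g^n,\beta^{n-1})-S^{n-1}|\le a_n\ell_{n-1}^{-1-o(1)}+Cs_n\le\varepsilon_n.\tag{4.6}$$
Summing over the stages, with $S^{-1}=0$, we get
$$(g^n+u^n)''=\sum_{i\le n}\chi_i(S^i-S^{i-1})+O(\varepsilon^2)=\chi_nS^n+\sum_{i<n}(\chi_i-\chi_{i+1})S^i+O(\varepsilon^2).$$
Since $\chi_i$ decreases with $i$, this is $O(\varepsilon)$ uniformly in $n$. All supports lie within $\varepsilon$ of $J$. This proves admissibility and closes the induction. Outside the sets $B_i^+$, every $\chi_i$ equals $1$, which gives the second assertion.

Finally, $\Delta_j^n$ is a sum of at most $2k$ terms $\pm(g_j^n)'h^*f$, where $h$ is admissible and $f=\beta^n_i-\beta_i^{n-1}$. Write $f=K_{\omega_n}*f+\Phi'$ with $\|\Phi\|\le C\omega_n$. Since $h^*\Phi'=(\Phi\circ h)'$, integration by parts shows that $\Phi'$ contributes $O(\omega_n/w_n)$ to $K_{w_n}*\Delta_j^n$. Hence
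$$|K_{w_n}*\Delta^n_j|\le K_{w_n}*H+C\varepsilon_n^2,\qquad H\ge0,\quad\int H\le C\theta_n.$$
For each $x\in B_n$, the integral of $H$ over $[x-w_n,x+w_n]$ is thus at least $c\varepsilon_nw_n$. A maximal $2w_n$-separated subset of $B_n$ gives the required cover. $\square$

By (3.1) and (4.5),
$$|X_v(g^n,x)-X_v(g^i,x)|\le a_{i+1}^{1-o(1)}\qquad(n\ge i,\ |v|\le Cb^i).\tag{4.7}$$

We stop at a stage $M$ so large that $\|\alpha-K_{\ell_M}*\alpha\|\le\varepsilon^2$. None of our constants depends on $M$.

**Proposition 4.2.** *Fix $t,\lambda>0$ and $0\le\gamma\le1$ with $b\gamma<\lambda$. Let $k$ be a constant with $2\|\alpha\|/(k-2)\le t\varepsilon/2$. Suppose that $E\setminus F_M\subset\bigcup_{n\le M}W_n$, where $W_n$ is a union of $n$-cells, and that*
$$\mathbb E|W_n|\le a_n^\lambda,\qquad\mathbb E\theta_n\le w_n^\lambda\quad(n\le M),\qquad\mathbb E\int p^M\le a_M^\lambda.$$
*Then $\alpha$ is equivalent to a function of type $(t,\gamma)$.*

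*Proof.* Apply Lemma 2.2 with $g=g^M+u^M$ and $\beta=\beta^M$. As in (4.6), replacing $g^M$ by $g$ changes $S$ and $\sum g_{j*}\beta_j$ by $O(\varepsilon^2)$. So $|\sum g_{j*}\beta_j|\le t\varepsilon/2+O(\varepsilon^2)$ everywhere, and $\nu_j=O(\varepsilon^2)$ outside $\bigcup B_n^+$.

By Lemma 3.2(2), $\alpha-\sum\beta_j=O(\varepsilon^2)$ outside the tripled cells of the $W_n$ and the set $\{p^M>\varepsilon\}$. By Lemma 3.2(3), $p^M\ge\varepsilon/2$ on each $(M+1)$-cell meeting the latter set.

For all these exceptional intervals together,
$$\mathbb E\sum|I|^{1-\gamma}\le\sum_n\big(w_n^{\lambda-\gamma-o(1)}+Ca_n^{\lambda-\gamma}\big)+a_M^{\lambda-b\gamma-o(1)}\le e^{-c\Lambda}.$$
Choose an outcome for which the sum is at most this bound. The $2k+1$ admissible pull-backs change the sum only by a constant factor. $\square$

An edge of a path is *$\delta$-isolated* if every other edge of the path with the same label has its source at distance more than $\delta$ from the source of this edge. In a path of length one, both edges are $\delta$-isolated for every $\delta$.

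**Lemma 4.3.** *Let $0\le n'\le n\le n'+C$, $|v|\le Cb^n$ and $x,z\in\mathbb R$. Consider the event that $|X_v(g^n,x)-z|\le a_n$ and that the $g^n$-path from $o$ to $v$ has an $a_{n'}^{0.4}$-isolated edge with source within $\varepsilon/4$ of $E$. Its probability is at most $a_n^{1-o(1)}/a_{n'}$.*

*Proof.* By (4.7), on this event the $g^{n'-1}$-path has an $a_{n'}^{0.4}/2$-isolated edge with source within $\varepsilon/3$ of $E$. Condition on $\mathcal F_{n'-1}$ and fix such an edge.

Let $n'\le i<n$. Condition on $\mathcal F_{i-1}$ and on all stage $i$ variables except the offset $\xi$ of this edge. Since $d_i\ll a_{n'}^{0.4}$, the variable $\xi$ affects no other edge. So $X_v(g^i,x)$ is monotone in $\xi$, with derivative of modulus at least $4^{-|v|}$. Its conditional density is therefore at most $a_n^{-o(1)}/a_i$.

By (4.7), the event requires $|X_v(g^i,x)-z|\le a_{i+1}^{1-o(1)}$ for each such $i$. Multiplying the conditional bounds $a_n^{-o(1)}a_{i+1}/a_i$ proves the lemma. $\square$

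## 5 Thin sets: proof of Proposition 2.5

Choose $Q$ with $6b^{-Q}\le0.1\gamma$. Choose $c_0$ so that every interval in (2.2) has length at most $a_Q$. The intervals with $a_n\le|I|<a_{n-1}$ have total length at most $a_{n-1}^\gamma$. Sort them into $Q$ classes according to $n$ modulo $Q$.

Split off the truncation of the given function at $\pm t\varepsilon$. Divide the remainder among the $Q$ classes, using a partition of unity on the doubled intervals. By Lemma 2.1, it suffices to reach type $(t'',\min(1.3\gamma,1))$, for an arbitrary fixed $t''>0$, in the following situation. The function $\alpha$ vanishes outside a finite union $E=\bigcup_{m\ge1}E^m$, where $E^m$ is a union of $n_m$-cells, and
$$n_m=q+mQ\quad(0\le q<Q),\qquad|E^m|\le a_{n_m}^{0.9\gamma}.\tag{5.1}$$
Fix $k$ as in Proposition 4.2, and take $M$ larger than every $n_m$ with $E^m\ne\emptyset$.

**Choice of the sets.** Put $P_m=2^m-1$ and $F^0=\emptyset$. At stage $n=n_m$, *discard* a cell $I$ of $E^m$ if there is a $g^n$-path of length between $1$ and $P_{m-1}+1$ such that:

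- its first source is within $a_n$ of $I$;
- its last source is within $a_n$ of $E^m$;
- its other sources are within $a_n$ of $F^{m-1}$.

Let $W_n$ be the union of the discarded cells, and obtain $F^m$ by adding the remaining cells to $F^{m-1}$. At all other stages $W_n$ is empty. Put $F_n=F^m$ and $D_n=P_m$ for $n_m\le n<n_{m+1}$, and $F_n=\emptyset$, $D_n=0$ for $n<n_1$. Since $b^Q\ge2$, we have $D_n\le b^n$.

**Lemma 5.1.** *For $n\ge n_m$, no $g^n$-path of length $P_m$ has all its sources within $a_{n_m}/2$ of $F^m$.*

*Proof.* This is trivial for $m=0$. For the inductive step, let $n=n_m$ and take a path with all sources within $a_n$ of $F^m$. Call a source *new* if it is within $a_n$ of a retained cell of $E^m$, and *old* otherwise.

By induction, there are at most $P_{m-1}$ consecutive old sources. The discarding rule then excludes two new sources. So the path has at most $2P_{m-1}+1=P_m$ sources, and its length is less than $P_m$. For $n>n_m$, use (4.7). $\square$

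A $D$-tree contains the sources of a path of length $D$. Hence $p^M=0$.

**The discarded cells.** Let $n=n_m$, $\bar a=a_{n_{m-1}}$ and $n'=n_{m-1}+R$. Suppose $I$ is discarded, and restart the offending path at the centre of $I$. It now ends within $a_n^{1-o(1)}$ of the centre of a cell of $E^m$, and its interior sources are within $a_n^{1-o(1)}$ of $F^{m-1}$.

We claim that this path has an $\bar a^2$-isolated edge. We may assume that it has an interior source, and it suffices to show that this source is more than $\bar a^2$ from every other source.

Otherwise there is a subpath whose endpoints are within $\bar a^2$ of each other and whose sources are all within $2\bar a^2$ of $F^{m-1}$. As long as its first and last labels agree, delete both end edges. Since consecutive labels differ, this leaves a positive even number of edges, with endpoints within $\bar a^{2-o(1)}$ of each other. The remaining label sequence can be repeated without backtracking. Doing so gives a path of length $P_{m-1}$ with sources within $\bar a^{2-o(1)}$ of $F^{m-1}$. This contradicts Lemma 5.1 and proves the claim.

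We have $a_{n'}^{0.4}\le\bar a^2$ and $a_{n'}\ge\bar a^6\ge a_n^{0.1\gamma}$. Apply Lemma 4.3, and sum over label sequences and over pairs of cells. This gives
$$\mathbb E|W_n|\le a_n\cdot a_n^{2(0.9\gamma-1)}\cdot a_n^{1-0.1\gamma-o(1)}\le a_n^{1.6\gamma}.\tag{5.2}$$

**The quantities $\theta_n$.** The set $F_{n-1}$ has at most $a_{n-1}^{0.9\gamma-1-o(1)}$ boundary points. Call $x$ *exceptional* if some $X_v(g^n,x)$ with $|v|\le D_n$ lies within $2a_{n-1}$ of $\partial F_{n-1}$, or within $a_n$ of $F_n\setminus F_{n-1}$. The exceptional set has measure at most $a_{n-1}^{0.9\gamma-o(1)}$.

For any other $x$, the sets $\Omega$ defining $\beta^n(x)$ and $\beta^{n-1}(x)$ both agree with $\{v:X_v(g^n,x)\in F_{n-1}\}$ up to depth $D_n$. By Lemma 5.1, the depths $D_n$ and $D_{n-1}$ give the same weights $\Psi_j(x)$ for this set. So, off the exceptional set,
$$\beta_j^n-\beta_j^{n-1}=\Psi_j\Phi',\qquad\Phi'=(K_{\ell_n}-K_{\ell_{n-1}})*\alpha,\qquad\|\Phi\|\le Ca_{n-1}.$$

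The step function $\Psi_j$ has at most $a_{n-1}^{0.9\gamma-1-o(1)}$ jumps. Write $\Psi_j\Phi'=(\Psi_j\Phi)'-\Phi\Psi_j'$. The convolution of the first term with $K_{\omega_n}$ is at most $Ca_{n-1}/\omega_n\le\varepsilon_n^2$. The second term is a measure of mass at most $a_{n-1}^{0.9\gamma-o(1)}$. Therefore
$$\theta_n\le a_{n-1}^{0.9\gamma-o(1)}\le a_n^{0.89\gamma}\le w_n^{1.35\gamma}.$$
Proposition 4.2 with $\lambda=1.35\gamma$ completes the proof. $\square$

## 6 Sets of small measure: proof of Proposition 2.4

By truncation and Lemma 2.1, we may assume that $\alpha$ vanishes outside a finite union of intervals $E$ with $|E|\le e^{-c\Lambda}$. We must reach type $(t'',10^{-6})$ for an arbitrary fixed $t''>0$. Fix $k$ as in Proposition 4.2, and put $\mu=10^{-4}$.

Let $L_n=1$ for $1\le n\le R+1$, and $L_n=\min(3n,2L_{n-R-1})$ afterwards. Then $L_n=3n$ for large $n$. Fix $n_0>2R$ such that $L_{n-2R}\ge2n+2$ for $n\ge n_0$, and put $D_n=\max(n-n_0,0)$. Choose $c_0$ so that $|E|\le a_{n_0}^2$, and take $M\ge n_0$.

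**Choice of the sets.** Put $F_0=E$. For $n\ge1$, set
$$F_n'=F_{n-1}\setminus Z_n,\qquad F_n=F_n'\setminus Y_n,$$
where $Y_n$ removes short cycles and $Z_n$ removes likely roots of large trees, as follows.

Consider all $g^n$-paths of length between $1$ and $L_n$ whose sources are within $a_n$ of $F_{n-1}$ and whose endpoints are within $a_n$ of each other. Let $Y_n$ be the union of the $n$-cells within $2a_n$ of their starting points. Then:

$(G_n)$ *Every $g^n$-path of length between $1$ and $L_n$, with sources within $a_n$ of $F_n$, has endpoints more than $a_n$ apart.*

For an $\mathcal F_{n-1}$-measurable set $F$, define
$$q_n(x;D,F)=\mathbb P\big(\{v:X_v(g^{n-1}+\phi^n,x)\in F\}\text{ contains a }D\text{-tree at }o\ \big|\ \mathcal F_{n-1}\big).$$
Let $Z_n=\emptyset$ for $n\le n_0$. For $n>n_0$, let $Z_n$ be the union of the $n$-cells on which the mean of $q_n(\cdot\,;D_n,F_{n-1})$ exceeds $a_n^{2\mu}$. Then $F_n'$ is $\mathcal F_{n-1}$-measurable, and for every $n$-cell $I$,
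$$\frac1{|I|}\int_Iq_n(x;D_n,F_n')\,dx\le a_n^{2\mu}\qquad(n\ge n_0).\tag{6.1}$$
For $n=n_0$, this holds because $|E|\le a_{n_0}^2$.

**Lemma 6.1.** $\mathbb E|Y_n|\le a_n^\mu$.

*Proof.* If $x\in Y_n$, some $g^n$-path from $x$ of length between $1$ and $L_n$ ends within $a_n^{1-o(1)}$ of $x$ and has its sources within $a_n^{1-o(1)}$ of $F_{n-1}$.

This path has an $a_{n-1}^{0.4}$-isolated edge. Indeed, suppose its length is at least two, and put $m=n-R-1$. The corresponding $g^m$-path has its sources within $a_m$ of $F_m$. Since $L_n\le2L_m$, property $(G_m)$ separates a middle source from all the others by $a_m$. For $g^n$, the separation is at least $a_m/2>a_{n-1}^{0.4}$.

Lemma 4.3 now gives $\mathbb P(x\in Y_n)\le a_n^{1-o(1)}/a_{n-1}\le a_n^{9\mu}$. Integrate over $[-2,2]$. $\square$

**The relevant subtree.** Fix $n\ge n_0$ and $x$, and put $m=n-2R$. Let $T=T_n(x)$ be the subtree spanned by those $v$ with $|v|\le D_n+1$ whose $g^m$-path from $x$ has all its sources within $a_m$ of $F_m$. It is $\mathcal F_m$-measurable. By $(G_m)$, its sources are more than $a_m$ apart.

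In what follows we change the system $g^m$, the starting point and individual positions only by $O(a_{m+1})$. By (3.1), all positions then move by less than $a_m/8$. This has two consequences.

(a) For $F\subset F_m$ and $D\le D_n+1$, the weights $\Psi^D$ and the existence of a $D$-tree at $o$ depend only on the positions in $T$. Indeed, on any geodesic from $o$, the first source outside $T$ cannot land in $F$. If $T$ is empty, these quantities vanish.

(b) At each stage $i\ge n-R$, distinct edges of $T$ depend on disjoint sets of noise variables. Indeed, $d_i\le a_m^2$, and edges with a common source have different labels.

**Lemma 6.2.** *Let $G=g^{n-1}+\phi^n$, let $u$ be $u^{n-1}$ or $u^{n-1}+\phi^{n+1}$, and let $|\tau_v|\le\ell_n$ be fixed numbers. Given $\mathcal F_{n-1}$, the laws of*
$$\big(X_v(G+u,x)+\tau_v\big)_v\qquad\text{and}\qquad\big(X_v(G,x+\tau_o)\big)_v,$$
*where $v$ runs over the sources of $T$, differ by at most $a_n^{5\mu-o(1)}$ in total variation.*

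*Proof.* Condition also on all noise except the stage $n$ offsets $\xi_e$ of the edges of $T$. By (b), both families, with the targets included, are Markov chains indexed by $T$, with the same root position. Their edge maps are $\tilde H_e+\xi_e$ and $H_e+\xi_e$, where
$$\|\tilde H_e-H_e\|\le C\ell_n,\qquad\|\tilde H_e'-H_e'\|\le Ca_n^{1/2}.$$

From a source at $y$, the next position is uniform on $H_e(y)+[-a_n,a_n]$. From a target at $z$, it has density $H_e'/(2a_n)$ on $\{|H_e-z|\le a_n\}$. Replacing $H_e$ by $\tilde H_e$ changes either law by $O(\ell_n/a_n)=O(a_n^{5\mu})$. Sum over the edges. $\square$

**Lemma 6.3.** *For $n\ge n_0$, we have $\mathbb E|Z_{n+1}|\le a_{n+1}^\mu$ and $\mathbb E\int p^n\le a_n^\mu$.*

*Proof.* Condition on $\mathcal F_{n-1}$ and use the system $G$. Let $v$ be a grandchild of $o$ in $T$. Its position ranges over an interval of length $Ca_n$, with density at most $C/a_n$. By (b), this position is independent of the noise on the edges beyond $v$. So (6.1) bounds the probability of a $D_n$-tree at $v$ with positions in $F_n'$ by $Ca_n^{2\mu}$.

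For grandchildren with different parents, these events are independent, again by (b). Therefore
$$q_n(x;D_n+1,F_n')\le Ca_n^{4\mu}\qquad\text{for every }x.$$

Since $F_n\subset F_n'$, Lemma 6.2 with $u=u^{n-1}+\phi^{n+1}$ and $\tau_v=0$ gives $\mathbb E\,q_{n+1}(x;D_{n+1},F_n)\le Ca_n^{4\mu}$. By Markov's inequality,
$$\mathbb E|Z_{n+1}|\le Ca_n^{4\mu}a_{n+1}^{-2\mu}\le a_{n+1}^\mu.$$

Next, Lemma 6.2 with $u=u^{n-1}$ and $\tau_v=\ell_nt_v$ gives
$$\mathbb E(p^n\mid\mathcal F_{n-1})\le K_{\ell_n}*q_n(\cdot\,;D_n,F_n')+a_n^{5\mu-o(1)}.$$
Integrate over $[-2,2]$ and use (6.1). $\square$

The next lemma is the central estimate. It shows that refining the smoothing length hardly changes local averages of $\beta$, although $g^n$ contains corrections that depend on the noise.

**Lemma 6.4.** *For $n>n_0$ and $m=n-2R$,*
$$\mathbb E\int\Big|K_{\omega_n}*\big(\beta_j[g^n,\ell_n,D_n,F_m]-\beta_j[g^n,\ell_{n-1},D_n,F_m]\big)\Big|\le a_n^{0.002}.$$

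*Proof.* Write $a=a_n$. Fix $x_0\in[-2,2]$ and let $T=T_n(x_0)$. By (a), only $T$ matters for $|x-x_0|\le\omega_n$.

Change the smoothing length at one source at a time. The weights are affine in each indicator $1_{\{v\in\Omega\}}$, and they vanish if $o\notin\Omega$. So the convolution at $x_0$ is a sum, over the sources $v$ of $T$, of terms
$$I=\int K_{\omega_n}(x_0-x)\,\varphi(X_v)\,H\big((X_{v'})_{v'\ne v}\big)\,dx.$$
Here $\varphi=(K_{\ell_n}-K_{\ell_{n-1}})*f$, with $f=1_{F_m}$ if $v\ne o$ and $f=\alpha1_{F_m}$ if $v=o$. The functions $\varphi$ and $H$ are $\mathcal F_m$-measurable and bounded, with Lipschitz constants at most $\ell_n^{-1-o(1)}$. Moreover, $\varphi$ has a primitive bounded by $C\ell_{n-1}\le a^{0.999}$. It suffices to prove that $\mathbb EI^2\le Ca^{0.005}$.

Choose stages $n-R\le i_1<i_2<n$ with
$$a^{0.621}\le a_{i_1}\le a^{0.62},\qquad a^{0.791}\le a_{i_2}\le a^{0.79}.$$
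Condition on $\mathcal F_{i_1-1}$. For an edge $e$ of $T$, let $y_e$ be the position of its source for the system $g^{i_1-1}$ started at $x_0$. Put $\rho=a^{0.619}$. By (3.1), in every configuration used below this source stays within $\rho$ of $y_e$. Since $\rho\ll d_{i_2}$, the noise terms of stages $i_1$ and $i_2$ attached to $e$ are affine on this neighbourhood.

*Step 1: removing the corrections.* On an edge $e$ labelled $l$, the map is
$$g_l^{i_1-1}+u_l^{i_1-1}+\sum_{i=i_1}^n\phi_l^i+\sum_{i=i_1}^{n-1}u_l^i.$$
Replace the last sum by the constant $\kappa_e=\sum_{i_1\le i<i_2}u_l^i(y_e)$. By (4.5), the error near $y_e$ is at most $C(w_{i_1}\rho+w_{i_2}^2)\le a^{1.02}$. Hence $I$ changes by at most $a^{0.01}$.

The constants $\kappa_e$ are $\mathcal F_{i_2-1}$-measurable, and $|\kappa_e|\le Cw_{i_1}^2\le Ca^{0.015}a_{i_2}$. By (b), the stage $i_2$ offset $\xi_e$ now enters only through $\xi_e+\kappa_e$. Given all other variables, these offsets are independent and uniform in $[-a_{i_2},a_{i_2}]$. So deleting the $\kappa_e$ changes $\mathbb EI^2$ by at most $a^{0.01}$.

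*Step 2: passing to affine maps.* Condition on everything except the stage $i_1$ offsets and slopes $(\xi_e,\eta_e)$. Each edge map is now a fixed map with bounded second derivative, plus $\xi_e+\eta_e(y-z_e)$, where $|z_e-y_e|\le d_{i_1}$.

Replace the fixed map by its tangent line at $y_e$. The error is $O(\rho^2)$, so $I$ again changes by at most $a^{0.01}$. The edge maps have become independent random affine maps $A_e$.

*Step 3: moving one source.* Let $\bar y$ be the reference position of $v$. Put $\sigma_0=a^{0.325}$ and $\tau_0=\sigma_0\rho$. For $|\sigma|\le\sigma_0$ and $|\tau|\le\tau_0$, let
$$B(y)=y+\tau+\sigma(y-\bar y).$$
Replace $A_e$ by $A_eB^{-1}$ on each edge at $v$. This transformation of $(\xi_e,\eta_e)$ has Jacobian $(1+\sigma)^{-1}$. It moves $\xi_e$ by $O(\sigma_0d_{i_1})$ and $\eta_e$ by $O(\sigma_0)$. Since $d_{i_1}s_{i_1}=a_{i_1}$, it changes their law by $O(\sigma_0/s_{i_1})=O(a^{0.008})$ in total variation.

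If $v\ne o$, the transformation sends $X_v$ to $BX_v$ and fixes every other position. So it turns $I$ into
$$I_B=\int K_{\omega_n}(x_0-x)\,\varphi(BX_v)\,H\big((X_{v'})_{v'\ne v}\big)\,dx.$$
If $v=o$, the substitution $x\mapsto Bx$ gives the same conclusion up to an error $O(\sigma_0+\tau_0/\omega_n)=O(a^{0.2})$. In both cases,
$$\mathbb EI^2=\mathbb EI_B^2+O(a^{0.008}).\tag{6.2}$$

*Step 4: averaging over $B$.* Let $y\neq y'$ lie within $\rho$ of $\bar y$. Use $z=By'$ and $\sigma$ as variables, so that $By=z+(1+\sigma)(y-y')$. The variable $z$ ranges over an interval of length at most $4\tau_0$. For fixed $z$, the variable $\sigma$ ranges over an interval. The bound on the primitive of $\varphi$ gives
$$\Big|\frac1{4\sigma_0\tau_0}\iint\varphi(By)\varphi(By')\,d\sigma\,d\tau\Big|\le\frac{Ca^{0.999}}{\sigma_0|y-y'|}.\tag{6.3}$$

Expand $I_B^2$ as an integral over pairs $(x,x')$. Pairs with $|x-x'|<a^{0.665}$ contribute $O(a^{0.005})$. For the other pairs, the two positions of $v$ are at least $a^{0.665+o(1)}$ apart, so (6.3) is at most $a^{0.009-o(1)}$. Thus the average of $I_B^2$ over $B$ is $O(a^{0.005})$, and (6.2) proves the lemma. $\square$

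**Completion of the proof.** For $n\le n_0$ we have $\beta^n=0$ and $\theta_n=0$. For $n>n_0$, put $m=n-2R$. Lemmas 6.1 and 6.3 give
$$\mathbb E|F_m\setminus F_n|\le Ca_m^\mu\le Ca_n^{\mu/36}.$$
We pass from $\beta^{n-1}$ to $\beta^n$ by five changes.

1. Replace $D_{n-1}$ by $D_n$. By Lemmas 3.2(2) and 6.3, the expected $L^1$ error is at most $a_{n-1}^\mu$.
2. Replace $F_{n-1}$ by $F_m$. By Lemma 3.2(4), the expected $L^1$ error is at most $a_n^{\mu/36-o(1)}$.
3. Replace $g^{n-1}$ by $g^n$. By Lemma 3.2(3), the error is at most $a_n^{1-o(1)}/\ell_{n-1}\le a_n^{4\mu}$.
4. Replace $\ell_{n-1}$ by $\ell_n$, and use Lemma 6.4.
5. Replace $F_m$ by $F_n$, with the same bound as in the second change.

It follows that $\mathbb E\theta_n\le a_n^\lambda\le w_n^\lambda$ with $\lambda=2\cdot10^{-6}$. Take $W_n=Y_n\cup Z_n$. Lemmas 6.1 and 6.3 supply the other hypotheses of Proposition 4.2, which gives type $(t'',10^{-6})$. $\square$

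## 7 Proof of Theorem 1.1

Apply Proposition 2.3, then Proposition 2.4, and then Proposition 2.5 until $\gamma=1$. This takes a fixed number of steps, so we can keep $t\le1/2$ throughout. We obtain the following statement, with absolute constants.

**Proposition 7.1.** *Let $\varepsilon$ be sufficiently small. Let $\alpha$ be continuous and supported in $[-r,r]$, with $r\le1$ and $\|\alpha\|\le\varepsilon$. Then*
$$h_\alpha=s\,W\,h_{\tilde\alpha},$$
*where $s$ and $\tilde\alpha$ are admissible, $\|N_s\|_{C^1}\le C\varepsilon^{1/3}$ and $\|\tilde\alpha\|\le\varepsilon/2$. The factor $W$ is a balanced word of length at most $C\Lambda$ in letters $h_\beta$ with $\operatorname{supp}\beta\subset[-3,3]$ and $\|\beta\|\le C\varepsilon^{1/3}$.*

Every element of $\mathrm{Diff}^2_c(\mathbb R)$ is conjugate to one supported in $[-1/2,1/2]$. These elements form a connected topological group, which is generated by any neighbourhood of the identity. So it suffices to treat such an $f$ with $\|N_f\|\le\varepsilon_*$, where $\varepsilon_*$ is as small as we wish.

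Apply Proposition 7.1 successively with $\varepsilon=2^{-i}\varepsilon_*$, $i\ge0$. The supports of the remainders stay in $[-1,1]$, because their enlargements have a small sum.

A nonempty balanced word has the form $xAx^{-1}B=[x,A]AB$, where $AB$ is balanced and shorter. So each $W$ can be removed one commutator at a time. This gives relations
$$y_0=f,\qquad y_m=s_m[A_m,B_m]\,y_{m+1}\quad(m\ge0),\tag{7.1}$$
in which some factors may be trivial. Step $i$ contributes $O((i+1)^2)$ relations. For each map in these relations, $N$ is supported in $[-4,4]$ and bounded by $\delta_m=(2^{-i}\varepsilon_*)^{1/4}$. Also $\|N_{s_m}\|_{C^1}\le\delta_m$. The numbers $\delta_m$ decrease faster than every power of $m$.

We next make the supports compact. Choose a smooth $\chi$ equal to $1$ on $(-\infty,7]$ and to $0$ on $[8,\infty)$, and write $\tilde h=\mathrm{id}+\chi\cdot(h-\mathrm{id})$. Define $\sigma_m$ by
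$$\tilde y_m=\sigma_m[\tilde A_m,\tilde B_m]\,\tilde y_{m+1}.\tag{7.2}$$
Then $\sigma_m=s_m$ on $(-\infty,6]$. The maps in (7.1) are affine on $[4,\infty)$, so $\sigma_m$ is smooth on $[5,\infty)$, and $\|\sigma_m-\mathrm{id}\|_{C^3}\le C\delta_m$. Moreover, $\tilde y_0=f$. After an affine conjugation, we may assume that all maps in (7.2) are supported in a fixed compact subinterval of $(1/2,1)$.

Choose $\Pi\in\mathrm{Diff}^\infty_c(\mathbb R)$ with $\Pi(x)=x/(1+x)$ on $[0,1]$. The intervals $\Pi^m((1/2,1))$ are disjoint and converge to $0$. For maps $h_m$ supported in $(1/2,1)$, put
$$\langle h_m\rangle=\prod_{m\ge0}\Pi^mh_m\Pi^{-m}.$$
This operation respects products. On the relevant intervals, each derivative of $\Pi^{\pm m}$ grows at most polynomially in $m$. Hence, if $\|h_m-\mathrm{id}\|_{C^l}$ decreases faster than every power of $m$, the conjugates tend to the identity in $C^l$, and $\langle h_m\rangle\in\mathrm{Diff}^l_c(\mathbb R)$.

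We therefore have two identities in $\mathrm{Diff}^2_c(\mathbb R)$:
$$\langle\tilde y_m\rangle=\langle\sigma_m\rangle\,[\langle\tilde A_m\rangle,\langle\tilde B_m\rangle]\,\langle\tilde y_{m+1}\rangle,\qquad\langle\tilde y_m\rangle=f\,\Pi\langle\tilde y_{m+1}\rangle\Pi^{-1}.$$
They show that $f$ and $\langle\sigma_m\rangle$ have the same image in the abelianization. The latter map belongs to $\mathrm{Diff}^3_c(\mathbb R)$, which is perfect by [Ma3]. So $\mathrm{Diff}^2_c(\mathbb R)$ is perfect.

Finally, $\mathrm{Diff}^2_+(S^1)$ is connected, and a cutoff writes each element near the identity as a product of two diffeomorphisms supported in proper arcs. So this group is perfect too. Both groups are simple by Epstein's theorem. $\square$

## 8 Open problems

Our proof is confined to dimension one. It uses the fact that every continuous function is the logarithmic derivative $N_h$ of some diffeomorphism, so that $N_h$ can be split by arbitrary continuous weights. In higher dimensions, the top derivatives of a map satisfy compatibility conditions that such a splitting destroys.

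**Problem 8.1.** Is $\mathrm{Diff}^{n+1}_c(\mathbb R^n)$ perfect for $n\ge2$?

Continuity of $N_h$ allowed us to stop the construction of Section 4 at a finite stage, although the estimates do not depend on that stage.

**Problem 8.2.** Is the group of sense-preserving circle diffeomorphisms with Lipschitz derivative perfect?
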